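\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,bbm,mathtools}
\usepackage[UKenglish]{babel}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathbbm{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bnu}{{\boldsymbol{\nu}}}
\newcommand{\eps}{\varepsilon}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}

\title{ASEP with a general initial condition and a moving wall: comparison to TASEP\\ with a logarithmic error}
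\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the asymmetric simple exclusion process (ASEP) on $\Z$ with jump rates $\frac{1}{1-q}$ and $\frac{q}{1-q}$, started from an arbitrary configuration and possibly blocked by an arbitrary moving wall. We prove that its height at any site and any time $T$ has the law of the TASEP height with the same data, up to an error of at most $\frac{C}{1-q}\log\frac{2+T}{1-q}$ in Wasserstein distance. The constant $C$ is universal.

Consequently, every one-point limit theorem for TASEP heights on a scale larger than $\log T$ holds for ASEP as well. This includes the product laws at shocks and the variational laws created by a wall.

For the step initial condition, we couple the entire height profiles monotonically. This yields Airy$_2$ fluctuations even after arbitrary bounded symmetric rates, depending on the bond and on the particle, are added to TASEP.
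\end{abstract}

\section{Introduction}

The asymmetric simple exclusion process (ASEP) entered probability theory with the work of Spitzer \cite{Spi70}. Particles occupy distinct sites of $\Z$. Independently of each other, they try to jump one step to the right with rate $p$ and one step to the left with rate $\nu<p$, and attempts towards occupied sites fail. We fix the unit of time by $p-\nu=1$, so that
\begin{equation}\label{eq:rates}
p=\frac{1}{1-q},\qquad \nu=\frac{q}{1-q},\qquad q\in[0,1).
\end{equation}
The case $q=0$ is the totally asymmetric process (TASEP).

The fluctuations of TASEP are understood in great generality, because its evolution from any initial condition is the lower envelope of evolutions from step initial conditions \cite{Sep98}. Besides the convergence to the KPZ fixed point \cite{MQR21}, one knows product laws at shocks \cite{FN15,FGN19} and the laws produced by a wall that moves in front of the particles \cite{BBF21,FG24}; see \cite{FG26} for a half-space version. Gernholt \cite{Ger24} treated a wall and a general initial condition together, by means of the identity
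\begin{equation}\label{eq:ger}
\begin{aligned}
\Pb(x_n(T)>s)=\Pb\bigl(&x^{\rm step}_n(t)>s-f(T-t)\ \ \forall t\in[0,T],\\
&x^{\rm step}_{n+1-i}(T)>s-x_i(0)\ \ \forall i\le n\bigr).
\end{aligned}
\end{equation}
Here $x_n$ is the $n$-th particle of a TASEP behind the wall $f$, and $x^{\rm step}$ is a TASEP without wall started from $x_n^{\rm step}(0)=1-n$.

Universality predicts that none of the resulting limit laws depends on $q$. However, the envelope property and \eqref{eq:ger} both fail for $q>0$, and results for ASEP have required separate methods. Tracy and Widom \cite{TW09} solved the step initial condition by the Bethe ansatz, and Borodin and Olshanski \cite{BO17} related this case to a determinantal process. Nejjar \cite{Nej21} treated shocks between the densities $0$ and $1$. Convergence to the KPZ fixed point is the subject of \cite{QS23,ACH24a,ACH24b}. These three works take a scaling limit at fixed $q$, for initial data close to a single macroscopic density. They do not cover macroscopic shocks or walls.

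\paragraph{New results on ASEP with a wall.}
We show that the one-point distributions of ASEP and TASEP agree far more closely than universality requires, and before any limit is taken. Theorem~\ref{th:main} states that
\begin{equation}\label{eq:intro}
\sum_{n}\bigl|\Pb(x^q_n(T)>s)-\Pb(x^0_n(T)>s)\bigr|\le \frac{C}{1-q}\log\frac{2+T}{1-q}
\end{equation}
for every $q$, $T$ and $s$, every initial condition and every wall. The left hand side is the Wasserstein distance between the two heights at site $s$. For fixed $q$, the error is of order $\log T$, whereas KPZ fluctuations are of order $T^{1/3}$. To our knowledge, no quantitative comparison that is uniform in the initial condition was available before, with or without a wall.

Since \eqref{eq:intro} has no assumptions, it does not matter whether the site $s$ lies in a rarefaction fan, at a shock, or at the boundary of the region influenced by the wall. Theorem~\ref{th:positions} converts it into a statement on particle positions. In this way the limit laws of \cite{BBF21,FG24,Ger24} carry over to ASEP, see Corollary~\ref{cor:limits}.

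\paragraph{Key techniques and related work.}
The generator of ASEP is that of TASEP plus $\nu$ times the generator of the symmetric exclusion process. The idea of interpolating between the two semigroups and estimating the symmetric term is due to Quastel and Sarkar \cite{QS23}, who use Dirichlet forms. We use correlation inequalities instead, guided by the following analogy. The symmetric part acts as a viscosity $\nu\,\partial_x^2h$. For the inviscid equation, Oleinik's inequality \cite{Ole57} says $\partial_x^2h\le C/t$, which suggests a total effect of order $\nu\log T$.

To implement this, we run ASEP from the given data and pair it with a TASEP that runs backwards from the observation point. The pairing is a self-duality function of ASEP. Such dualities go back to \cite{Sch97,BCS14}, and product forms like ours appear in \cite{BC20,CFG21}. The outcome is an extension of \eqref{eq:ger} with an explicit remainder, see Proposition~\ref{pro:identity}.

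We bound the remainder using three properties of the law of TASEP with step initial condition. First, the probability of a height profile decreases when the profile is raised. This fixes the sign of the remainder. Second, the law is log-supermodular, also when profiles are shifted vertically against each other. This separates the remainder from the unknown ASEP configuration. Both properties are in the spirit of the Gibbs property and the monotonicity of line ensembles \cite{BF14,CH14}, but we derive them directly from the dynamics. Third, the mean profile satisfies Oleinik's inequality on the lattice, with the bound $2/t$. Here we use the Laguerre and Charlier ensembles \cite{Joh00,KOR02} and the Toda equation for their gap probabilities. The proof of \eqref{eq:intro} contains no asymptotic analysis.

\paragraph{Related results without a wall.}
For the step initial condition, the first property implies that additional symmetric jumps raise the whole height profile stochastically. Together with \eqref{eq:intro}, this squeezes a large class of inhomogeneous models between two processes at logarithmic distance, see Theorem~\ref{th:step}. No exact solution is known for these models, yet all of them have Airy$_2$ fluctuations.

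\paragraph{Outline.}
Section~\ref{sec:results} contains the main results and Section~\ref{sec:examples} two examples. In Section~\ref{sec:identity} we derive the finite-time identity, and in Section~\ref{sec:step} the three properties of TASEP. They are combined in Section~\ref{sec:comparison}. Section~\ref{sec:asymptotics} deals with the large-time asymptotics, and Appendix~\ref{app} with orthogonal polynomial ensembles.

\section{Main results}\label{sec:results}

\subsection{Finite-time comparison for general initial condition and wall}

A \emph{height function} is a map $h:\Z\to\Z$ such that $\eta(x)\coloneqq h(x-1)-h(x)\in\{0,1\}$ for all $x$. The site $x$ is occupied if $\eta(x)=1$. A jump from $x$ to $x+1$ raises $h(x)$ by one, and the opposite jump lowers it by one. The particle with label $n$ is at $x_n=\inf\{x:h(x)<n\}\in\Z\cup\{\pm\infty\}$. Thus labels increase to the left, and
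\begin{equation}\label{eq:labels}
x_n>s\iff h(s)\ge n .
\end{equation}

A \emph{wall} is a non-decreasing c\`adl\`ag function $f:[0,\infty)\to\Z$. At time $t$, jumps from $f(t)$ to $f(t)+1$ are suppressed. In the presence of a wall, we require that the initial height function $h_0$ vanishes on $[f(0),\infty)$. Then all particles start weakly to the left of the wall and the labels start at $1$. We write $f\equiv+\infty$ if there is no wall, and in this case $h_0$ is arbitrary.

Given $h_0$ and $f$, let $h^q_t$ and $x^q_n(t)$ denote the height function and the particle positions of the process with rates \eqref{eq:rates}. Set
\[
\cE(q,T)=\frac{1}{1-q}\log\frac{2+T}{1-q}.
\]

\begin{thm}\label{th:main}
There is a universal constant $C$ such that for all $q\in[0,1)$, $T\ge0$ and $s\in\Z$, for every initial condition, and with any wall or without a wall,
\begin{equation}\label{eq:main}
\sum_{n\in\Z}\bigl|\Pb(h^q_T(s)\ge n)-\Pb(h^0_T(s)\ge n)\bigr|\le C\,\cE(q,T).
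\end{equation}
Equivalently, there is a coupling such that $\E|h^q_T(s)-h^0_T(s)|\le C\,\cE(q,T)$.
\end{thm}

Theorem~\ref{th:main} is proven in Section~\ref{sec:proof_main}. By conditioning, it also holds for random initial conditions and walls that are independent of the dynamics.

\begin{remark}
The order of the bound is attained for $T=(1-q)^{-3}$ and $q\to1$, see Example~\ref{ex:sharp}. We do not know whether the logarithm is necessary for fixed $q$. Note also that Theorem~\ref{th:main} concerns one site at a time. We compare joint distributions only for the step initial condition.
\end{remark}

\subsection{Large-time asymptotics for ASEP with general initial condition and wall}

Let $q$, $s$, $h_0$ and $f$ depend on $T$ in any way, and suppose $a_T/\cE(q,T)\to\infty$. By Theorem~\ref{th:main}, $(h^q_T(s)-b_T)/a_T$ converges in distribution if and only if $(h^0_T(s)-b_T)/a_T$ does, and the limits coincide.

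For positions, some restriction is needed, since the variance of an isolated particle depends on $q$. The main condition below says that the tagged particle is not asked to travel at the maximal speed. We write $u_n$ for the initial position of particle $n$.

\begin{thm}\label{th:positions}
Fix $q\in[0,1)$ and $\delta\in(0,1)$, and set $k=\lceil\log^2T\rceil$. There is a constant $C=C(q,\delta)$ such that the following holds for all $T\ge C$ and all $h_0$, $f$, $n$, $s$. Suppose that $s\le u_{n+k}+(1-\delta)T$ and, if there is a wall, that $n\ge\delta T$. Then
\[
\Pb(x^0_n(T)>s+k^2)-\frac{C}{\log T}\le\Pb(x^q_n(T)>s)\le\Pb(x^0_n(T)>s-k^2)+\frac{C}{\log T}.
\]
\end{thm}

In the next statement, the initial condition and the wall may depend on $T$. We omit integer parts.

\begin{cor}\label{cor:limits}
Fix $q\in[0,1)$, $\alpha>0$, $d\ge1$ and $\xi<1-d\alpha$, and suppose that $u_j\ge-dj-\mathrm{const.}$ for $j\ge1$. If
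\[
\lim_{T\to\infty}\Pb(x^0_{\alpha T}(T)>\xi T-ST^{1/3})=F(S)\quad\text{for all }S\in\mathbb{R},
\]
then $\Pb(x^q_{\alpha T}(T)>\xi T-ST^{1/3})$ converges to $F(S)$ at all continuity points of $F$.
\end{cor}

Both results are proven in Section~\ref{sec:asymptotics}.

\subsection{Height profiles for the step initial condition}

Let $h_0(x)=\max(-x,0)$ and suppose that there is no wall. For a bounded array $\bnu=(\nu_{n,x})$ of non-negative numbers, consider the exclusion process in which particle $n$ jumps from $x$ to $x+1$ with rate $1+\nu_{n,x}$, and from $x+1$ to $x$ with rate $\nu_{n,x}$. We denote its height function by $h^\bnu_t$.

\begin{thm}\label{th:step}
Suppose that $0\le\nu_{n,x}\le\frac{q}{1-q}$ for all $n$ and $x$. For each $T\ge0$, there is a coupling of the three height profiles such that
\[
h^0_T(x)\le h^\bnu_T(x)\le h^q_T(x)\quad\text{for all }x\in\Z
\]
and $\sup_x\E[h^q_T(x)-h^0_T(x)]\le C\,\cE(q,T)$.
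\end{thm}

\begin{cor}\label{cor:airy}
In Theorem~\ref{th:step}, let $q$ and $\bnu$ depend on $T$ in such a way that $(1-q)T^{1/3}/\log T\to\infty$. Fix $v\in(-1,1)$, and set $\chi=\frac14(1-v^2)$ and $x(\tau)=\lfloor vT+2\chi^{1/3}T^{2/3}\tau\rfloor$. Then
\[
\frac{(T-x(\tau))^2/(4T)-h^\bnu_T(x(\tau))}{\chi^{2/3}T^{1/3}}\longrightarrow\mathcal{A}_2(\tau)
\]
in the sense of finite-dimensional distributions, where $\mathcal{A}_2$ is the Airy$_2$ process.
\end{cor}

Up to the logarithm, the condition on $q$ is necessary. Indeed, if $1-q$ is of order $T^{-1/3}$, then ASEP converges to the KPZ equation instead \cite{ACQ11}.

The factor $\log T$ arises from integrating the following estimate, which is the lattice version of Oleinik's inequality. The hydrodynamic limit predicts the value $\frac1{2t}$ inside the rarefaction fan.

\begin{prop}\label{pro:oleinik}
Let $\rho_t(x)$ be the probability that site $x$ is occupied at time $t>0$ in a TASEP with step initial condition. Then $0\le\rho_t(x)-\rho_t(x+1)\le 2/t$ for all $x\in\Z$.
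\end{prop}

\section{Half-$d$-periodic and step initial conditions}\label{sec:examples}

Consider the half-$d$-periodic initial condition $u_n=-\lfloor d(n-1)\rfloor$. Without a wall, the particle with label $\alpha T$ is near $g_\alpha T$ at time $T$, where $g_\alpha=1-2\sqrt\alpha$ for $\alpha\le d^{-2}$ and $g_\alpha=1-d^{-1}-d\alpha$ otherwise. In both cases $g_\alpha<1-d\alpha$, and a wall can only slow the particle down. Therefore Corollary~\ref{cor:limits} applies to all limit laws in Section~3 of \cite{Ger24}, both in the interior and on the boundary of the region influenced by the wall. The choice $d=1$ gives the laws of \cite{BBF21,FG24} for the tagged particle.

\begin{example}
Let $d=4$ and $f(t)=\lfloor t/2\rfloor$. The wall creates a shock between the densities $\frac14$ and $\frac12$, which contains the particle with label $T/8$ at time $T$. The decoupling theorem of \cite{Ger24} and Corollary~\ref{cor:limits} give, for every $q\in[0,1)$,
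\[
\lim_{T\to\infty}\Pb\bigl(x^q_{T/8}(T)>\tfrac14T-ST^{1/3}\bigr)=F_{\rm GOE}\bigl(16^{1/3}S\bigr)\,F_{\rm GOE}\bigl((\tfrac{16}{9})^{1/3}S\bigr).
\]
\end{example}

\begin{example}\label{ex:sharp}
We show that the logarithm cannot be dropped from \eqref{eq:main}. Take the step initial condition, no wall, and $q=e^{-\beta}\ge\frac12$. Let $X$ be a random walk from $0$ that jumps left with rate $p$ and right with rate $\nu$. By G\"artner's transformation \cite{Gae88}, $\E q^{h^q_T(0)}=\E q^{h_0(X_T)}$. Since $q^j\Pb(X_T=-j)=\Pb(X_T=j)$, this is at most $2\Pb(X_T\ge0)$. Moreover,
\[
\Pb(X_T=j)=q^{j/2}e^{-T\tanh(\beta/4)}\,\Pb(\tilde X_T=j),
\]
where $\tilde X$ jumps with rate $\sqrt{p\nu}$ in either direction. The last probability is at most $C(pT)^{-1/2}$. Summing over $j\ge0$ and using Jensen's inequality, we find
\[
\beta\,\E h^q_T(0)\ge T\tanh(\beta/4)+\tfrac12\log(T/p)-C .
\]
For $T=p^3$, this gives $\E h^q_T(0)\ge\frac14T+p\log p-Cp$. On the other hand, $\E h^0_T(0)=\frac14T+\mathcal{O}(T^{1/3})$ by \cite{Joh00,LR10}. Hence the left hand side of \eqref{eq:main} is at least $(\frac14-o(1))\,\cE(q,T)$ as $q\to1$.
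\end{example}

\section{A finite-time identity for ASEP}\label{sec:identity}

By translation, we may assume $s=0$ in Theorem~\ref{th:main}.

\paragraph{Notation.}
For $g:\Z\to\Z$, we call $x$ a \emph{valley} of $g$ if $g(x-1)-2g(x)+g(x+1)=1$, and a \emph{peak} if this expression equals $-1$. Let $e_x$ be the indicator function of $x$. We write $\nabla_x\Phi(g)=\Phi(g+e_x)-\Phi(g)$ and
\[
\cL^+\Phi(g)=\sum_{x\text{ valley}}\nabla_x\Phi(g),\qquad
\cL^-\Phi(g)=\sum_{x\text{ peak}}\bigl(\Phi(g-e_x)-\Phi(g)\bigr).
\]
With $\cS=\cL^++\cL^-$, the generator of ASEP is $\cL_q=p\cL^++\nu\cL^-=\cL^++\nu\cS$. A superscript $h$ or $G$ indicates the variable on which an operator acts.

Let $\cH$ be the set of height functions that vanish far to the right and for which all sites far to the left are occupied. In Section~\ref{sec:proof_main} we reduce the general case to $h_0\in\cH$.

Let $\cY$ be the countable set of all $G:\Z\to\Z$ such that $\zeta(x)\coloneqq G(x)-G(x-1)\in\{0,1\}$ for all $x$, and $G(x)=G_0(x)\coloneqq\max(x,0)$ for large $|x|$. With the pointwise order, $G_0$ is the smallest element of $\cY$. We view the sites $y_1<y_2<\cdots$ with $\zeta=1$ as particles, so that $G(x)\ge n$ if and only if $y_n\le x$.

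Let $(G_t)_{t\ge0}$ be the process with generator $\cL^+$ started from $G_0$, independent of the ASEP. It is a mirrored TASEP with step initial condition: its particles $y_n(t)=1-x_n^{\rm step}(t)$ jump to the left. We fix $T>0$ and record the influence of the wall by
\[
M_t=\min_{0\le r\le t}G_r(f(T-r)),\qquad t\in[0,T],
\]
with $M_t=+\infty$ if there is no wall.

For the processes on $\cH$ and $\cY$, the number of peaks and valleys up to time $T$ is at most a constant plus a Poisson variable. So the expected jump rates are bounded on $[0,T]$. This justifies Kolmogorov's equations and the summations by parts below for bounded functions.

\subsection{The duality function}

For $h\in\cH$ and $G\in\cY$, set $\ell=h+G$ and $\Lambda(h,G)=\min_x\ell(x)\ge0$. Note that
\begin{equation}\label{eq:Lambda0}
\Lambda(h,G_0)=h(0).
\end{equation}
Since $\ell(x)\to\infty$ as $x\to-\infty$, there is a leftmost minimiser of $\ell$, and it satisfies $\eta(x)=1$.

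Let $(\gamma_x)_{x\in\Z}$ be independent with $\Pb(\gamma_x\ge j)=q^j$ for $j=0,1,2,\dots$. We define
\begin{equation}\label{eq:D}
D_n(h,G)=\Pb\Bigl(\min_{x:\,\eta(x)=1}\{\ell(x)-\gamma_x\}\ge n\Bigr)=\prod_{x:\,\eta(x)=1}\Pb\bigl(\gamma_x\le\ell(x)-n\bigr).
\end{equation}
The minimum is almost surely attained, by the Borel--Cantelli lemma. The function $D_n$ is increasing in $G$. It satisfies $D_n\le\Id_{\Lambda\ge n}$, with equality if $q=0$. Conversely, at the $i$-th particle of $h$ we have $\ell(x_i)\ge\max(\Lambda,i-1)$. A union bound gives
\begin{equation}\label{eq:Dlower}
1-D_n(h,G)\le(l+p)\,q^{l+1-n}\qquad\text{for integers }1\le n\le l\le\Lambda(h,G).
\end{equation}

\begin{lem}\label{lem:duality}
For all $q\in[0,1)$ and $n\in\Z$, we have $\cL^h_qD_n=\cL^G_qD_n$.
\end{lem}

\begin{proof}
By continuity, we may assume $q>0$. We first note that
\begin{equation}\label{eq:Dproduct}
D_n(h,G)=\prod_{x:\,\eta(x)=1}\bigl(1-q^{\ell(x)+1-n}\bigr).
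\end{equation}
This is clear if $\Lambda\ge n$. Otherwise, the leftmost $x$ with $\ell(x)<n$ has $\eta(x)=1$ and $\ell(x)=n-1$, so both sides vanish.

Fix $x$. Changing $h(x)$ or $G(x)$ affects only the factors of the sites $x$ and $x+1$. Let $\Pi$ be the product of all other factors and let $z=q^{\ell(x+1)+1-n}$. As $\ell(x)=\ell(x+1)+\eta(x+1)-\zeta(x+1)$, the function $D_n$ equals $\Pi$ times the entry of the following table. The rows show $\eta(x)\eta(x+1)$.
\[
\begin{array}{c|cc}
 &\zeta(x+1)=0&\zeta(x+1)=1\\ \hline
00&1&1\\
01&1-z&1-z\\
10&1-z&1-z/q\\
11&(1-qz)(1-z)&(1-z)^2
\end{array}
\]
The moves $10\to01$ of $\eta$ and $01\to10$ of $\zeta$ have rate $p$, and the opposite moves have rate $qp$. Using $p(1-q)=1$, we find that the site $x$ contributes to $(\cL_q^h-\cL_q^G)D_n$ the product of $z\Pi$ and the entry of the next table. The columns show $\zeta(x)\zeta(x+1)$.
\[
\begin{array}{c|cccc}
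 &00&01&10&11\\ \hline
00&0&0&0&0\\
01&0&-1&0&-1\\
10&0&0&1&1/q\\
11&0&-(1-z)&q(1-z)&0
\end{array}
\]
In all sixteen cases, the contribution equals $J_x-J_{x+1}$, where
\[
J_x=\eta(x)\zeta(x)\,q^{\ell(x)+1-n}\prod_{y\ne x:\,\eta(y)=1}\bigl(1-q^{\ell(y)+1-n}\bigr).
\]
Since $J_x=0$ for large $|x|$, the sum over $x$ vanishes.
\end{proof}

\subsection{Interpolation between ASEP and TASEP}

\begin{prop}\label{pro:identity}
Let $h_0\in\cH$, $n\ge1$ and $j\ge0$. Then
\begin{equation}\label{eq:identity}
\begin{aligned}
\E D_n(h^q_T,G_0)={}&\E\bigl[D_n(h_0,G_T)\Id_{M_T\ge n+j}\bigr]\\
&+\nu\int_0^T\E\bigl[\cS^GD_n(h^q_{T-t},G_t)\Id_{M_t\ge n+j}\bigr]dt+R_1-R_2,
\end{aligned}
\end{equation}
where $R_1\ge0$ and $0\le R_2\le Tq^{j+1}$. If $j=0$, then $R_1=0$.
\end{prop}

\begin{proof}
Set $\Psi(t)=\E[D_n(h^q_{T-t},G_t)\Id_{M_t\ge n+j}]$ for $t\in(0,T]$, and $\Psi(0)=\E D_n(h^q_T,G_0)$. Without a wall, Lemma~\ref{lem:duality} gives
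\[
\Psi'(t)=\E\bigl[(\cL^{+,G}-\cL_q^h)D_n\bigr]=-\nu\,\E[\cS^GD_n],
\]
which is \eqref{eq:identity} with $R_1=R_2=0$.

With a wall, choose $0=t_0<\dots<t_L=T$ such that $f(T-t)$ takes a constant value $f_i$ on each interval $(t_i,t_{i+1}]$. Since $G_t(x)$ is non-decreasing in $t$, almost surely $M_t=\min_{i'\le i}G_{t_{i'}}(f_{i'})$ on this interval. So the indicator is determined at time $t_i$, and on $(t_i,t_{i+1})$ we get
\[
\Psi'(t)=\E\Bigl[\bigl(-\nu\cS^GD_n+p\,\eta(f_i)\nabla^h_{f_i}D_n\bigr)(h^q_{T-t},G_t)\,\Id_{M_t\ge n+j}\Bigr].
\]
The second term accounts for the suppressed jump. We have $h^q_{T-t}(f_i)=0$, and $G_t(f_i)\ge n+j$ whenever the indicator equals one. The jump would replace the factor $1-q^{G_t(f_i)+1-n}$ in \eqref{eq:D} by $1-q^{G_t(f_i+1)+1-n}$. Hence the second term lies in $[0,q^{j+1}]$. We let $R_2$ be its total contribution.

It remains to consider the jumps of $\Psi$. Their total size is $R_1=\sum_i(\Psi(t_i)-\Psi(t_i+))$, and each summand is non-negative because the indicator can only decrease. If $j=0$ and the indicator decreases at $t_i$, then $G_{t_i}(f_i)<n$. Before time $T-t_i$, the wall was at most at $f_i$, so $h^q_{T-t_i}(f_i)=0$ almost surely. Thus $\Lambda(h^q_{T-t_i},G_{t_i})<n$ and $D_n$ vanishes. This shows $R_1=0$ for $j=0$.
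\end{proof}

For $q=0$ and $j=0$, Proposition~\ref{pro:identity} and \eqref{eq:Lambda0} reduce to
\begin{equation}\label{eq:tasep}
\Pb(h^0_T(0)\ge n)=\Pb\bigl(\Lambda(h_0,G_T)\ge n,\ M_T\ge n\bigr),
\end{equation}
which is \eqref{eq:ger} written in terms of heights.

\section{The law of TASEP with step initial condition}\label{sec:step}

For $t>0$ and $N\ge1$, we write $\mu_t(G)=\Pb(G_t=G)>0$ and $\mu^N_t(G)=\Pb(G_t=G,\,M_t\ge N)$. For bounded $\Phi$, a summation by parts gives
\begin{equation}\label{eq:parts}
\E\bigl[\cS\Phi(G_t)\Id_{M_t\ge N}\bigr]=\sum_{G\in\cY}\ \sum_{x\text{ valley of }G}\bigl(\mu^N_t(G)-\mu^N_t(G+e_x)\bigr)\nabla_x\Phi(G).
\end{equation}
The purpose of this section is to control the right hand side.

\subsection{Monotonicity}

Let $\hat\Pb_G$ be the law of the process $(\hat G_r)$ with generator $\cL^-$ started from $G\in\cY$. Its particles jump to the right. If each label uses the same Poisson clock for all starting points, then ordered profiles stay ordered.

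\begin{lem}\label{lem:monotone}
We have $\mu_t(G)=e^{-t}\,\hat\Pb_G(\hat G_t=G_0)$. If $x$ is a valley of $G$, then
\begin{itemize}
\item[(a)] $\mu_t(G)\ge\mu_t(G+e_x)$;
\item[(b)] $\mu^N_t(G)-\mu^N_t(G+e_x)\le\mu_t(G)-\mu_t(G+e_x)$;
\item[(c)] $\mu^N_t(G)\ge\mu^N_t(G+e_x)$, provided that $G(x)+1<N$.
\end{itemize}
\end{lem}

\begin{proof}
Every element of $\cY$ has exactly one more valley than it has peaks. With respect to Lebesgue measure on the jump times, a trajectory from $G_0$ to $G$ has density $\exp(-\int_0^t\#\text{valleys})$. Under $\hat\Pb_G$, its time reversal has density $\exp(-\int_0^t\#\text{peaks})$. So for every event $A$ of trajectories,
\begin{equation}\label{eq:reversal}
\Pb\bigl(G_t=G,\ (G_r)_{r\le t}\in A\bigr)=e^{-t}\,\hat\Pb_G\bigl(\hat G_t=G_0,\ (\hat G_{t-r})_{r\le t}\in A\bigr).
\end{equation}
The event $\{\hat G_t=G_0\}$ is decreasing, as $G_0$ is the smallest profile. Hence the right hand side is decreasing in $G$ whenever $A$ is a decreasing event. The sure event gives (a). The event $A=\{M_t<N\}$ shows that $\mu_t-\mu_t^N$ is decreasing, which is (b).

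For (c), note that $G$ and $G+e_x$ differ only in the position of the particle with label $G(x)+1<N$. In the reversed process, a particle is blocked only by the next larger label. So particle $N$ has the same trajectory for both starting points. The event $\{M_t\ge N\}=\{y_N(r)\le f(T-r)\ \forall r\le t\}$ depends on this trajectory alone, and (c) follows from \eqref{eq:reversal}.
\end{proof}

\subsection{A lattice inequality}

Let $\hat\cY=\{G+k:\,G\in\cY,\,k\in\Z\}$ be the set of vertical translates. It is a distributive lattice under the pointwise minimum $\wedge$ and maximum $\vee$. We extend $\mu_t$ to $\hat\cY$ by $\mu_t(G+k)=\mu_t(G)$.

\begin{prop}\label{pro:lattice}
For all $g,g'\in\hat\cY$, we have $\mu_t(g)\mu_t(g')\le\mu_t(g\wedge g')\,\mu_t(g\vee g')$.
\end{prop}

\begin{proof}
For $g=G+k$, let $|g|=\sum_x(G(x)-G_0(x))$. Then $|g|+|g'|=|g\wedge g'|+|g\vee g'|$. For $\eps\in(0,1)$, set $F_t(g)=\hat\E_G[\eps^{|\hat G_t|}]>0$. By Lemma~\ref{lem:monotone}, $F_t\to e^t\mu_t$ as $\eps\to0$. It is therefore enough to prove the inequality for $F_t$.

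Let $r_x(g)=F_t(g-e_x)/F_t(g)$ if $x$ is a peak of $g$, and $r_x(g)=1$ otherwise. The monotone coupling gives $r_x\ge1$, and the backward equation reads
\begin{equation}\label{eq:backward}
\partial_t\log F_t(g)=\sum_x(r_x(g)-1).
\end{equation}
Write $u=g\wedge g'$, $v=g\vee g'$ and
\[
\theta(t)=\log\frac{F_t(u)F_t(v)}{F_t(g)F_t(g')}.
\]
Then $\theta(0)=0$. We show $\theta\ge0$ for all times by induction on $|g|+|g'|$. If this sum is zero, then $g$ and $g'$ are ordered and $\theta=0$. For the induction step, it suffices to prove that $\theta'(t)\ge0$ whenever $\theta(t)\le0$. By \eqref{eq:backward}, this follows if at such a time
\begin{equation}\label{eq:r}
r_x(u)+r_x(v)\ge r_x(g)+r_x(g')\quad\text{for every }x.
\end{equation}

\emph{Case 1: $g(x)\ne g'(x)$}, say $g(x)<g'(x)$. Then $u=g$ and $v=g'$ at the sites $x-1,x,x+1$. If $x$ is a peak of $g$, the pair $(g-e_x,g')$ has minimum $u-e_x$ and maximum $v$. The induction hypothesis gives $r_x(g)\le e^{\theta}r_x(u)\le r_x(u)$. Likewise, if $x$ is a peak of $g'$, the pair $(g,g'-e_x)$ gives $r_x(g')\le r_x(v)$. Both inequalities are trivial in the absence of a peak, and \eqref{eq:r} follows.

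\emph{Case 2: $g(x)=g'(x)$.} If $x$ is a peak of $g$, then it is a peak of $u$, and the pair $(g-e_x,g')$ again has minimum $u-e_x$ and maximum $v$. The same applies with $g$ and $g'$ exchanged. Thus
\begin{equation}\label{eq:r1}
r_x(u)\ge\max\{r_x(g),r_x(g')\}.
\end{equation}
If $x$ is a peak of both $g$ and $g'$, then it is a peak of $v$, and the induction hypothesis for $(g-e_x,g'-e_x)$ yields
\begin{equation}\label{eq:r2}
r_x(u)r_x(v)\ge r_x(g)r_x(g').
\end{equation}
Otherwise, \eqref{eq:r2} follows from \eqref{eq:r1} and $r_x(v)\ge1$. Together, \eqref{eq:r1} and \eqref{eq:r2} give
\[
r_x(u)+r_x(v)-r_x(g)-r_x(g')\ge\frac{(r_x(u)-r_x(g))(r_x(u)-r_x(g'))}{r_x(u)}\ge0.\qedhere
\]
\end{proof}

We use Proposition~\ref{pro:lattice} through the four functions theorem of Ahlswede and Daykin \cite{AD78}. It states that for non-negative functions $\varphi_1,\dots,\varphi_4$ on a finite distributive lattice,
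\begin{equation}\label{eq:AD}
\begin{gathered}
\varphi_1(g)\varphi_2(g')\le\varphi_3(g\wedge g')\varphi_4(g\vee g')\ \text{ for all }g,g'\\
\text{implies}\qquad\textstyle\sum\varphi_1\sum\varphi_2\le\sum\varphi_3\sum\varphi_4 .
\end{gathered}
\end{equation}
This extends to $\hat\cY$, which is an increasing union of finite sublattices. In particular, the FKG inequality holds for $\mu_t$, normalised on any sublattice of finite mass: increasing events are positively correlated, and so are decreasing events.

\subsection{The gradient of the density}

Let
\begin{equation}\label{eq:a}
\begin{aligned}
a_t(x)&=\E[G_t(x-1)-2G_t(x)+G_t(x+1)]\\
&=\sum_{G:\ x\text{ valley of }G}\bigl(\mu_t(G)-\mu_t(G+e_x)\bigr).
\end{aligned}
\end{equation}
Both lines equal the probability of a valley at $x$ minus the probability of a peak. After mirroring, Proposition~\ref{pro:oleinik} says that $0\le a_t(x)\le2/t$.

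\begin{proof}[Proof of Proposition~\ref{pro:oleinik}]
The lower bound is Lemma~\ref{lem:monotone}(a). The particle-hole symmetry $G(x)\mapsto G(-x)+x$ preserves the law of $G_t$, so we may assume $x\le0$.

Let $Q_{n,m}(t)=\Pb(G_t(n-m)\ge n)$ be the probability that particle $n$ has made at least $m$ jumps. Then $Q_{n,m}=Q_{m,n}$ and $Q_{0,m}=1$. Fix $n\ge1$, set $m=n-x\ge n$ and $Q=Q_{n,m}$, and denote time derivatives by primes. Define
\[
\begin{aligned}
A&=Q_{n-1,m-1}-Q,&\quad A_1&=Q_{n,m-1}-Q,&\quad A_2&=Q_{n-1,m}-Q,\\
B&=Q-Q_{n+1,m+1},&\quad B_1&=Q-Q_{n,m+1},&\quad B_2&=Q-Q_{n+1,m}.
\end{aligned}
\]
By Corollary~\ref{cor:toda} in the appendix,
\begin{align}
Q\bigl(nm(A-B)-t^2Q''\bigr)&=nmAB-t^2Q'^2\ge0,\label{eq:T0}\\
Q\bigl(m(A_1-B_1)-(tQ')'\bigr)&=mA_1B_1-tQ'^2,\label{eq:T1}\\
nA_2B_2&\ge tQ'^2.\label{eq:T2}
\end{align}

We have $A=\Pb(G_t(x)=n-1)$. Within the sublattice $\{G\in\cY:G(x)=n-1\}$, the numbers $A_1$ and $A_2$ are the probabilities of the increasing events $\{G(x+1)=n\}$ and $\{G(x-1)=n-1\}$. Their intersection says that $x$ is a valley of height $n-1$. As valleys are filled with rate one, it has probability $Q'>0$. The FKG inequality gives $A_1A_2\le AQ'$.

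Similarly, $B=\Pb(G_t(x)=n)$. Within $\{G(x)=n\}$, the numbers $B_1$ and $B_2$ are the probabilities of the decreasing events $\{G(x-1)=n-1\}$ and $\{G(x+1)=n\}$. Their intersection says that $x$ is a peak of height $n$. By Lemma~\ref{lem:monotone}(a), it has probability at most $Q'$. Hence $B_1B_2\le BQ'$.

Multiplying the two inequalities and using \eqref{eq:T2}, we obtain $tA_1B_1\le nAB$. Now we subtract \eqref{eq:T0} from $t$ times \eqref{eq:T1}. The second derivatives cancel, and
\[
Q\bigl(tm(A_1-B_1)-tQ'-nm(A-B)\bigr)=m(tA_1B_1-nAB)\le0 .
\]
By \eqref{eq:T0} and $n\le m$, we also have $tQ'/m\le\sqrt{AB}\le\frac12(A+B)$. Therefore
\[
t(A_1-B_1)\le n(A-B)+\tfrac12(A+B).
\]
We sum this over $n\ge1$ with $x$ fixed. The left hand side sums to $t\,a_t(x)$. Since $A=\Pb(G_t(x)=n-1)$ and $B=\Pb(G_t(x)=n)$, the first term on the right sums to $1$ and the second to at most $1$.
\end{proof}

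\subsection{The main estimate}

The next bound holds for every $h$. This is why no information on the ASEP configuration is needed.

\begin{prop}\label{pro:key}
For all $q\in(0,1)$, $t>0$ and $h\in\cH$,
\begin{equation}\label{eq:key}
\sum_{n\in\Z}\,\sum_{G\in\cY}\ \sum_{x\text{ valley of }G}\bigl(\mu_t(G)-\mu_t(G+e_x)\bigr)\nabla^G_xD_n(h,G)\le\frac1q\min\Bigl\{1,\frac2t\Bigr\}.
\end{equation}
\end{prop}

\begin{proof}
All terms are non-negative, and only sites with $\eta(x)=1$ contribute. Fix such a site, and for $g\in\hat\cY$ define
\[
w_x(g)=\Pb\bigl(h(x)-\gamma_x<h(y)+g(y)-\gamma_y\ \text{ for all }y\ne x\text{ with }\eta(y)=1\bigr).
\]
This is an increasing function of $g$. Since $\Pb(\gamma_x\ge j-1)\le q^{-1}\Pb(\gamma_x\ge j)$ for all $j\in\Z$, it satisfies
\begin{equation}\label{eq:wshift}
w_x(g+1)\le q^{-1}w_x(g).
\end{equation}
The number $W_x(G)=w_x(G-G(x))$ is the probability that $x$ is the unique minimiser in \eqref{eq:D}. Hence $\sum_xW_x(G)\le1$. Raising $G(x)$ by one raises the minimum in \eqref{eq:D} by one if $x$ is the unique minimiser, and leaves it unchanged otherwise. Thus
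\[
\sum_{n\in\Z}\nabla^G_xD_n(h,G)=W_x(G).
\]

Let $V\subset\hat\cY$ consist of the $g$ with $(g(x-1),g(x),g(x+1))=(0,0,1)$, and let $U$ consist of the $g$ with $g(x)=1$. On $V$, set $\psi(g)=1-\mu_t(g+e_x)/\mu_t(g)\ge0$. For $g\le g'$ in $V$, Proposition~\ref{pro:lattice} applied to $g+e_x$ and $g'$ gives
\[
\mu_t(g+e_x)\mu_t(g')\le\mu_t(g)\mu_t(g'+e_x).
\]
So $\psi$ is decreasing on $V$. We apply \eqref{eq:AD} to
\[
\varphi_1=\mu_t\psi w_x\Id_V,\qquad\varphi_2=\mu_t\Id_U,\qquad\varphi_3=\mu_t\psi\Id_V,\qquad\varphi_4=\mu_tw_x\Id_U .
\]
If $g\in V$ and $g'\in U$, then $g\le g'$ at $x-1,x,x+1$, so $g\wedge g'\in V$ and $g\vee g'\in U$. The hypothesis of \eqref{eq:AD} now follows from Proposition~\ref{pro:lattice} and the monotonicity of $\psi$ and $w_x$.

Each $G\in\cY$ has exactly one translate in $U$. It has one translate in $V$ if $x$ is a valley, and none otherwise. Therefore $\sum\varphi_1$ is the contribution of $x$ to \eqref{eq:key}, and $\sum\varphi_2=1$. Further, $\sum\varphi_3=a_t(x)$ by \eqref{eq:a}, and $\sum\varphi_4\le q^{-1}\E W_x(G_t)$ by \eqref{eq:wshift}. So the left hand side of \eqref{eq:key} is at most
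\[
\frac1q\sum_{x:\,\eta(x)=1}a_t(x)\,\E W_x(G_t)\le\frac1q\sup_xa_t(x).
\]
Since $a_t(x)\le1$, Proposition~\ref{pro:oleinik} completes the proof.
\end{proof}

\section{Proofs of the finite-time comparisons}\label{sec:comparison}

\subsection{General initial condition and wall}\label{sec:proof_main}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume $s=0$, $q>0$ and $T>0$. We abbreviate $H^q=h^q_T(0)$ and $H^0=h^0_T(0)$, and $C$ denotes universal constants. In the first three steps, we suppose that $h_0\in\cH$ and set $K=h_0(0)+p(T+2)\ge2$.

\paragraph{Step 1: a lower bound.}
Let $n\ge1$, $j\ge0$ and $N=n+j$. Fix $h\in\cH$ and apply \eqref{eq:parts} to $\Phi=D_n(h,\cdot)$. By Lemma~\ref{lem:monotone}(c), the terms with $G(x)+1<N$ are non-negative. For the other terms, \eqref{eq:D} gives
\[
\nabla^G_xD_n(h,G)\le\eta(x)\,\Pb\bigl(\gamma_x=\ell(x)+1-n\bigr)\le\eta(x)(1-q)\,q^{h(x)+j}.
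\]
For each $x$, the weights $\mu_t^N(G+e_x)$ sum to at most one. Moreover, $\sum_x\eta(x)(1-q)q^{h(x)}=1$. Hence
\[
\E\bigl[\cS^GD_n(h,G_t)\Id_{M_t\ge N}\bigr]\ge-q^j.
\]
By independence, we can insert this into \eqref{eq:identity}. The left hand side of \eqref{eq:identity} is at most $\Pb(H^q\ge n)$. By \eqref{eq:Dlower} with $l=N$ and by \eqref{eq:tasep}, the first term on the right is at least $\Pb(H^0\ge N)-(N+p)q^{j+1}$. As $\nu=qp$, we obtain
\begin{equation}\label{eq:LB}
\Pb(H^q\ge n)\ge\Pb(H^0\ge n+j)-(n+j+2K)\,q^{j+1}.
\end{equation}

\paragraph{Step 2: an upper bound on the mean.}
We take $j=0$ in \eqref{eq:identity}, so that $R_1-R_2\le0$, and sum over $n\ge1$. By \eqref{eq:tasep}, the first terms on the right sum to at most $\E H^0$. For the integrand, we condition on $h^q_{T-t}$ and use \eqref{eq:parts}, Lemma~\ref{lem:monotone}(b) and Proposition~\ref{pro:key}. This gives
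\[
\sum_{n\ge1}\E D_n(h^q_T,G_0)\le\E H^0+p\int_0^T\min\Bigl\{1,\frac2t\Bigr\}dt .
\]
On the other hand, \eqref{eq:Lambda0} and \eqref{eq:Dlower} with $l=H^q$ imply
\[
H^q-\sum_{n\ge1}D_n(h^q_T,G_0)\le\sum_{i\ge1}\min\{1,(H^q+p)q^i\}\le p\bigl(1+\log(H^q+p)\bigr).
\]
Here we compared the sum with an integral and used $\log(1/q)\ge1-q$. Since $\E H^q\le h_0(0)+pT$, Jensen's inequality yields
\begin{equation}\label{eq:UB}
\E H^q-\E H^0\le Cp\log K .
\end{equation}

\paragraph{Step 3: the Wasserstein distance.}
The left hand side of \eqref{eq:main} equals
\[
\E H^q-\E H^0+2\sum_{n\ge1}\bigl(\Pb(H^0\ge n)-\Pb(H^q\ge n)\bigr)_+ .
\]
Choose $j=\lceil5p\log K\rceil$, so that $q^j\le K^{-5}$ and $j\le CK^2$. By \eqref{eq:LB}, the terms with $n\le K^2$ sum to at most
\[
\sum_n\Pb(n\le H^0<n+j)+CK^4q^j\le j+C.
\]
The variable $H^0$ is at most $h_0(0)$ plus a Poisson variable of mean $T$, so $\E(H^0)^2\le CK^2$. By Chebyshev's inequality, the terms with $n>K^2$ sum to at most $C$. Together with \eqref{eq:UB}, this bounds the left hand side of \eqref{eq:main} by $Cp\log K$.

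\paragraph{Step 4: general data.}
Let $h_0$ be arbitrary and set $R=\lceil20p(T+1)\rceil$. We remove all particles to the right of $R$, and we fill all sites to the left of $\min\{-R,f(0)\}$. In doing so, we keep the heights on $[-R,R]$. If $f(0)>R$, we also remove the wall. Up to an additive constant, the new initial condition lies in $\cH$ and has height at most $R$ at the origin. By Step~3, the new data satisfy \eqref{eq:main}.

Construct the processes with the old and the new data from the same Poisson clocks, with rates $p$ and $\nu$ at each site $x$ for raising and lowering $h(x)$. They agree at the origin at time $T$, unless clocks ring successively at $R,R-1,\dots,1$ or at $-R,-R+1,\dots,-1$ before time $T$. This has probability at most $2(2pT)^R/R!\le2e^{-R}$. In any case, the two heights differ by at most twice the number of rings at the origin. By the Cauchy--Schwarz inequality, their expected distance is at most $CRe^{-R/2}\le C$. The same holds for TASEP, and the triangle inequality for the Wasserstein distance completes the proof.
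\end{proof}

\subsection{Step initial condition}

\begin{proof}[Proof of Theorem~\ref{th:step}]
After mirroring, $h^\bnu_t$ is a process on $\cY$ started from $G_0$, with generator $\cL^++\cS_\bnu$. The operator $\cS_\bnu$ exchanges $G$ and $G+e_x$ at the same rate in both directions, and this rate depends only on $x$ and $G(x)$.

The processes generated by $\cL^\pm+\cS_\bnu$ preserve the order if we attach the clocks to pairs of a site and a height. Indeed, if $G\le G'$ and $G(x)=G'(x)$, then a valley of $G$ at $x$ is also a valley of $G'$, and a peak of $G'$ at $x$ is also a peak of $G$.

Each jump of $\cL^++\cS_\bnu$ has the same rate as the opposite jump of $\cL^-+\cS_\bnu$, and the total jump rates differ by one. As in Lemma~\ref{lem:monotone}, the law $\mu^\bnu_t(G)$ at time $t$ therefore equals $e^{-t}$ times the probability that the process generated by $\cL^-+\cS_\bnu$ and started from $G$ is at $G_0$ at time $t$. So $\mu^\bnu_t$ is a decreasing function on $\cY$.

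Let $\bnu\le\bnu'$ and let $\Phi$ be bounded and increasing. Let $\Phi_t(G)$ be the expectation of $\Phi$ after running the $\bnu'$-process from $G$ for a time $T-t$. Then $\Phi_t$ is increasing, and a summation by parts as in \eqref{eq:parts} shows that
\[
\frac{d}{dt}\sum_G\mu^\bnu_t(G)\Phi_t(G)=-\sum_G\mu^\bnu_t(G)\,\cS_{\bnu'-\bnu}\Phi_t(G)\le0 .
\]
Comparing $t=0$ with $t=T$, we see that $\mu_T^{\bnu'}$ stochastically dominates $\mu^\bnu_T$. We apply this to $0\le\bnu$ and to $\bnu\le\frac{q}{1-q}$. By Strassen's theorem \cite{Str65}, stochastic domination can be realised by an ordered coupling, and we glue the two couplings along $h^\bnu_T$. The bound on the mean difference follows from Theorem~\ref{th:main}.
\end{proof}

\section{Proofs of the large-time asymptotics}\label{sec:asymptotics}

We use two standard facts on TASEP with step initial condition. For fixed $\alpha\in(0,1)$ and $\eps>0$, we have
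\begin{equation}\label{eq:LLN}
\Pb\bigl(|y_{\lceil\alpha t\rceil}(t)+(1-2\sqrt\alpha)t|>\eps t\bigr)\le Ce^{-ct},
\end{equation}
see \cite{Joh00,Sep98}. For fixed $v\in(-1,1)$, the density $\E\zeta_t(\lfloor vt\rfloor)$ converges to $\frac12(1+v)$, see \cite{Ros81}. Here $\zeta_t$ denotes the increments of $G_t$.

\begin{lem}\label{lem:gaps}
Fix $\kappa\in(0,1)$ and let $k=\lceil\log^2T\rceil$. With probability at least $1-C/T$, we have $y_{j+1}(t)-y_j(t)\le k$ for all $j\ge\kappa T$ and all $t\in[0,T]$.
\end{lem}

\begin{proof}
The restriction of $\mu_t$ to the sublattice $\{g\in\hat\cY:g(x)=0\}$ is the law of $G_t-G_t(x)$. On this sublattice, the event $\{g(x-i)=0\}$ is increasing for $i\ge1$, and $\{g(x+1)=0\}$ is decreasing. By the FKG inequality they are negatively correlated. Iterating, we find
\begin{equation}\label{eq:holes}
\Pb\bigl(\zeta_t(x+1)=\dots=\zeta_t(x+k)=0\bigr)\le\prod_{i=1}^k\bigl(1-\E\zeta_t(x+i)\bigr).
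\end{equation}

Let $b(t)=1$ for $t\le\kappa T/2$, and $b(t)=-(1-\sqrt\kappa)t$ for $\kappa T/2<t\le T$. The density $\E\zeta_t(x)$ increases in $x$ because $a_t\ge0$, and $\E\zeta_t(1)\ge\frac12$ by the particle-hole symmetry. Hence, for large $T$, it is at least some $c>0$ at all $x\ge b(t)$. For these $x$, \eqref{eq:holes} is at most $e^{-ck}$. Moreover, $y_{\lceil\kappa T\rceil}(t)\ge b(t)$ with probability at least $1-Ce^{-cT}$. For $t\le\kappa T/2$ this is a Poisson tail bound, and otherwise it follows from \eqref{eq:LLN}.

With probability at least $1-Ce^{-cT}$, no jump occurs outside $[-2T,2T]$ until time $T$. Divide $[0,T]$ into $\lceil T^5\rceil$ equal intervals. With probability at least $1-C/T$, none of them contains two jumps, and then every configuration visited by the process is seen at an endpoint. A union bound over these endpoints and over $|x|\le2T+1$ proves the claim.
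\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:positions}]
By Theorem~\ref{th:main}, \eqref{eq:labels} and Markov's inequality,
\begin{equation}\label{eq:labelshift}
\Pb(x^0_{n+k}(T)>s)-\frac{C}{\log T}\le\Pb(x^q_n(T)>s)\le\Pb(x^0_{n-k}(T)>s)+\frac{C}{\log T}.
\end{equation}
It remains to trade the shift of the label for a shift of the position. By \eqref{eq:ger}, which in the absence of a wall also holds for two-sided initial conditions \cite[Theorem~2.1 and Remark~2.2]{Ger24}, $\Pb(x^0_n(T)>s)$ is the probability of
\[
E_n(s)=\bigl\{y_{n+1-i}(T)\le u_i-s\ \ \forall i\le n,\quad y_n(t)\le f(T-t)-s\ \ \forall t\le T\bigr\}.
\]
The second condition is omitted if there is no wall.

Let $\kappa=\delta^2/9$. With probability at least $1-C/T$, the event of Lemma~\ref{lem:gaps} occurs and, by \eqref{eq:LLN}, $y_j(T)\le-(1-\delta)T$ for all $j\le2\kappa T$. We claim that then, for $n'\in\{n-k,n\}$ and $s'\le s$,
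\begin{equation}\label{eq:inclusion}
E_{n'}(s'+k^2)\ \text{ implies }\ E_{n'+k}(s').
\end{equation}
For the wall condition, this holds because $n'\ge\kappa T$ and hence $y_{n'+k}(t)\le y_{n'}(t)+k^2$. The same argument covers the indices $i$ with $n'+1-i\ge\kappa T$. For the remaining $i\le n'+k$, we have $n'+k+1-i\le2\kappa T$, and so
\[
y_{n'+k+1-i}(T)\le-(1-\delta)T\le u_{n+k}-s\le u_i-s'.
\]
This proves \eqref{eq:inclusion}. We apply it with $(n',s')=(n,s)$ and $(n',s')=(n-k,s-k^2)$, and insert the results into \eqref{eq:labelshift}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limits}]
For $0<\delta<\min\{1,\alpha,1-d\alpha-\xi\}$, the assumptions of Theorem~\ref{th:positions} hold with $n=\alpha T$ and $s=\xi T-ST^{1/3}$ for all large $T$. The claim follows from $k^2=o(T^{1/3})$ and monotonicity in $S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:airy}]
For TASEP, that is, for $\bnu=0$, the stated convergence is known \cite{BF08}. The assumption on $q$ gives $\cE(q,T)=o(T^{1/3})$. Under the coupling of Theorem~\ref{th:step}, the difference of the rescaled heights of $h^\bnu_T$ and $h^0_T$ thus tends to zero in $L^1$ for each $\tau$.
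\end{proof}

\appendix
\section{Orthogonal polynomial ensembles}\label{app}

Let $\omega$ be a measure on $\mathbb{R}$ with infinite support such that $e^{\vartheta y}\omega(dy)$ is finite for $\vartheta$ near $0$. The $k$-point ensemble with weight $\omega$ is the probability measure proportional to $\prod_{i<j}(Y_i-Y_j)^2\prod_i\omega(dY_i)$. Fix a Borel set $I$. Let $P_k(\vartheta)$ be the probability that all points of the $k$-point ensemble with weight $e^{\vartheta y}\omega(dy)$ lie in $I$, and let $P_0=1$. Dots denote derivatives in $\vartheta$. The equality below is a form of the classical Toda equation.

\begin{lem}\label{lem:toda}
Let $k\ge1$, suppose $P_{k-1}>0$, and let $b^2$ be the variance of $Y_1+\dots+Y_k$ in the $k$-point ensemble. Then, at $\vartheta=0$,
\[
P_k\bigl(b^2(P_{k-1}-2P_k+P_{k+1})-\ddot P_k\bigr)=b^2(P_{k-1}-P_k)(P_k-P_{k+1})-\dot P_k^2\ge0 .
\]
\end{lem}

\begin{proof}
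Let $\pi_0,\pi_1,\dots$ be the orthonormal polynomials of $\omega$, and let $\Gamma_{ij}=\int_I\pi_i\pi_j\,d\omega$ for $0\le i,j\le k$. Then $0\le\Gamma\le1$ as a symmetric matrix. By Andr\'eief's identity, its leading principal minors are $P_1,\dots,P_{k+1}$. Let $\Sigma$ be the $2\times2$ Schur complement of the leading block of size $k-1$. Then $0\le\Sigma\le1$ and $\det\Sigma=P_{k+1}/P_{k-1}$.

Replacing $\pi_{k-1}$ by $\pi_k$ in $\det(\pi_{j-1}(Y_i))_{i,j\le k}$ multiplies this determinant by a symmetric polynomial $X$ of degree one. By orthonormality, $X$ has mean zero and variance one in the $k$-point ensemble. So $X=b^{-1}(\sum_iY_i-\E\sum_iY_i)$.

The entries of $P_{k-1}\Sigma$ are the minors of $\Gamma$ obtained by bordering the leading block with one row and one column. Let $\Id$ be the indicator that all $k$ points lie in $I$. Andr\'eief's identity and differentiation of the exponential tilt give
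\[
P_{k-1}\Sigma=\begin{pmatrix}\E[\Id]&\E[X\Id]\\ \E[X\Id]&\E[X^2\Id]\end{pmatrix}=\begin{pmatrix}P_k&\dot P_k/b\\ \dot P_k/b&P_k+\ddot P_k/b^2\end{pmatrix}.
\]
Taking determinants, we get $P_k\ddot P_k-\dot P_k^2=b^2(P_{k+1}P_{k-1}-P_k^2)$, which rearranges to the stated equality. The left hand side of that equality is $b^2P_kP_{k-1}\det(1-\Sigma)\ge0$.
\end{proof}

\begin{cor}\label{cor:toda}
The relations \eqref{eq:T0}, \eqref{eq:T1} and \eqref{eq:T2} hold for $m\ge n\ge1$ and $t>0$.
\end{cor}

\begin{proof}
By \cite[Proposition~1.4]{Joh00}, $Q_{n,m}(t)$ is the probability that all points of the $n$-point Laguerre ensemble, with weight $y^{m-n}e^{-y}dy$ on $(0,\infty)$, lie in $[0,t]$. Here $P_n(\vartheta)=Q_{n,m}((1-\vartheta)t)$, so $\dot P_n=-tQ'$ and $\ddot P_n=t^2Q''$. Further, $P_{n\pm1}=Q_{n\pm1,m\pm1}$, and the sum of the points has a Gamma distribution with variance $nm$. Lemma~\ref{lem:toda} gives \eqref{eq:T0}.

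By \cite{KOR02}, see also \cite[Section~1.1]{BF14}, $Q_{n,m}(t)$ is also the probability that all points of the $n$-point Charlier ensemble, with weight $t^y/y!$ on $\{0,1,2,\dots\}$, lie in $[m,\infty)$. Here $P_n(\vartheta)=Q_{n,m}(e^\vartheta t)$, so $\dot P_n=tQ'$ and $\ddot P_n=t(tQ')'$. Further, $P_{n\pm1}=Q_{n\pm1,m}$, and the sum of the points is a shifted Poisson variable with variance $nt$. Lemma~\ref{lem:toda} gives \eqref{eq:T2}. This representation holds for all $n,m\ge1$, so exchanging $n$ and $m$ gives \eqref{eq:T1}.
\end{proof}

\end{document}
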